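\documentclass[reqno,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\un}{\mathds{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\FC}{\operatorname{FC}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}

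\begin{document}

\title{Amenability of groupoid models for automatic and Garside monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a cancellative, left reversible, left automatic monoid $S$ we show that the groupoids associated to $S$ are amenable if and only if the boundary groupoid is a virtually abelian group. The boundary quotient of $C_r^*(S)$ is therefore nuclear only when it is subhomogeneous. For groups the result says that every amenable automatic group, and in particular every solvable one, is virtually abelian. We also consider cancellative right LCM monoids with a finite Garside family, which need not be reversible, and prove that every amenable subgroup of an isotropy group embeds in $\Z^k\rtimes\Sym(k)$ for some $k$. This covers all amenable subgroups of Garside groups and determines the maximal ideals of the boundary quotient of a Garside monoid.
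\end{abstract}

\maketitle

\section*{Introduction}

The reduced C$^*$-algebra $C_r^*(S)$ of a left cancellative monoid $S$ is usually studied through the \'etale groupoids $\G_P(S)$ and $\G(S)$ of Paterson and Spielberg, see \cite{Sp}, \cite{Li} and \cite{NS}. Schwartz \cite{Sch} defined a boundary quotient $C_r^*(S)/I$ for every such monoid and gave conditions under which it is modelled by the reductions $\partial\G_P(S)$ and $\partial\G(S)$. One of his conditions concerns an exotic norm, and in his main example he verifies it by deducing amenability of the boundary groupoid from a normal form. He asks which conditions on $S$ make these groupoids amenable.

It is sufficient that $S$ embeds in an amenable group \cite[Section~5.6]{CELY}, but Dor-On and B.~Li \cite{DL} have shown that this is not necessary, even for submonoids of groups. Complete answers are known for special families, such as Artin monoids \cite{CL}, \cite{LL}. A group is its own groupoid, so a structural answer can only be expected under a finiteness assumption. We take this assumption to be a normal form governed by a finite amount of data, and show that amenability is then a very rigid property.

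Our first result concerns cancellative monoids that are left reversible. For these $\partial\G(S)$ is the group of fractions of $S$. We prove in Theorem~\ref{thm:automatic} that if $S$ has an automatic structure for left multiplication, then
$$
\G(S)\text{ is amenable}\iff C_r^*(S)/I\text{ is nuclear}\iff \partial\G(S)\text{ is virtually abelian}.
$$
Taking $S$ to be a group, we find that \emph{every amenable automatic group is virtually abelian}. Already for solvable groups this is a long-standing problem, see the survey \cite{Re}. The nilpotent case was proved by Epstein et al.\ \cite[Chapter~8]{ECH} and the polycyclic case by Harkins \cite{Har}. Under the stronger assumption of biautomaticity, polycyclic subgroups were treated by Gersten and Short \cite{GS} and solvable groups by Roman'kov \cite{Ro}. Our proof uses no structure theory of groups. We insert a loop of the automaton at a suitable place in each normal form and show that this operation preserves invariant means. It follows that almost every normal form is periodic near that place, and the period turns out to have a power with finitely many conjugates. Our treatment of such loops is modelled on Mosher's treatment of central loops \cite{Mo}.

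Our second result needs no reversibility and applies to subgroups. It concerns cancellative right LCM monoids with a finite Garside family, a class that contains all Garside monoids and all finitely generated Artin monoids. Garside families were brought into the study of $\G(S)$ by X.~Li \cite{Li}. We prove in Theorem~\ref{thm:garside} that every amenable subgroup of every isotropy group of $\G(S)$ embeds in $\Z^k\rtimes\Sym(k)$ for some $k$. In particular, \emph{every amenable subgroup of a Garside group is finitely generated and virtually abelian}. For solvable subgroups this was proved by Lee \cite{Le}, following work of Charney, Meier and Whittlesey \cite{CMW}.

This theorem is an analogue of the theorem of Adams and Ballmann \cite{AB} on Hadamard spaces, and the idea of averaging horofunctions against an invariant measure is theirs. In place of a Hadamard space we use a lattice with an action of $\Z$, a point of view on Garside structures that can be found in \cite{HH}. In place of gradient flows we use Topkis's monotonicity principle for submodular functions \cite{To}. We also pass to a rigid lattice, in the spirit of Hamana's injective envelopes \cite{Ham}.

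Section~\ref{sec:prelim} recalls the groupoid models and automatic structures. The two main theorems are proved in Sections~\ref{sec:automatic} and~\ref{sec:garside}, which can be read independently. Section~\ref{sec:ideals} draws consequences for the ideal structure.

We do not answer Schwartz's question for all left cancellative monoids. Both proofs use right cancellation, and for monoids that are not reversible we only obtain a necessary condition for amenability. We also do not know whether the non-amenable groups that occur here must contain non-abelian free subgroups.

\section{Preliminaries on Monoids and Their Groupoids}\label{sec:prelim}

\subsection{The Groupoid Models}
We follow the notation of \cite{NS} and \cite{Sch}. Let $S$ be a countable left cancellative monoid with identity $e$. The left inverse hull $I_\ell(S)$ is the inverse semigroup of partial bijections of $S$ generated by the left translations. Each $h\in I_\ell(S)$ defines a partial isometry $\lambda_h$ on $\ell^2(S)$, and $C_r^*(S)$ is the closed span of these operators. The domains of elements of $I_\ell(S)$ form the semilattice $\J(S)$ of constructible right ideals. Every $s\in S$ defines a character $\chi_s$ of $\J(S)$, with $\chi_s(X)=1$ if and only if $s\in X$. The closure of these characters is denoted by $\Omega(S)$.

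The groupoid $\G_P(S)$ consists of the germs $[h,\chi]$, where $h\in I_\ell(S)$, $\chi\in\Omega(S)$ and $\chi(\dom h)=1$. Here $[h,\chi]=[h',\chi]$ if $h$ and $h'$ agree on some $X\in\J(S)$ with $\chi(X)=1$. The source of $[h,\chi]$ is $\chi$ and its range is $\chi(h^{-1}(\cdot))$. Spielberg's groupoid $\G(S)$ is the quotient in which $h$ and $h'$ only have to agree on a set $X\setminus\bigcup_{i=1}^mX_i$ with $X,X_i\in\J(S)$, $\chi(X)=1$ and $\chi(X_i)=0$. The boundary groupoid $\partial\G(S)$ is the reduction of $\G(S)$ to the closure $\partial\Omega(S)$ of the maximal characters.

Constructible ideals $X_1,\dots,X_m\subseteq X$, $m\ge1$, form a foundation set for $X\in\J(S)$ if every nonempty constructible ideal contained in $X$ meets one of them. The \textbf{boundary quotient} is $C_r^*(S)/I$, where $I$ is the ideal generated by the corresponding projections $\un_{X\setminus\bigcup_iX_i}$.

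Recall that $S$ is right LCM if $sS\cap tS$ is always empty or principal. In this case the nonempty constructible ideals are principal, and the nonzero elements of $I_\ell(S)$ have the form $st^{-1}$. The following facts are well known.

\begin{lemma}\label{lem:model}
Assume that $S$ embeds in a group, or that $S$ is cancellative and right LCM. Then $\G_P(S)=\G(S)$, this groupoid is Hausdorff, and $C_r^*(\G(S))\cong C_r^*(S)$. Moreover, $\G(S)$ is amenable if and only if $C_r^*(S)$ is nuclear.
\end{lemma}
\begin{proof}
In both cases an element of $I_\ell(S)$ with a fixed point is the identity on its domain. So in either groupoid $[h,\chi]$ is a unit precisely when $h$ is idempotent. Hence the groupoids coincide and the unit space is closed, that is, $\G(S)$ is Hausdorff. The orbit of $\chi_e$ is dense, so the regular representation at $\chi_e$ is faithful. Its image is $C_r^*(S)$ by \cite[Lemma~2.1]{NS}. Finally, a Hausdorff \'etale groupoid is amenable if and only if its reduced C$^*$-algebra is nuclear \cite[Theorem~5.6.18]{BO}.
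\end{proof}

\subsection{Reversible Monoids}
The monoid $S$ is \textbf{left reversible} if $sS\cap tS\neq\emptyset$ for all $s,t\in S$. If $S$ is also cancellative, then by Ore's theorem it embeds in its group of fractions $G=SS^{-1}$. Taking a common multiple of denominators, we see that
\begin{equation}\label{eq:thick}
\text{for every finite set }E\subseteq G\text{ there is }t\in S\text{ with }Et\subseteq S.
\end{equation}
In this situation no exotic norm appears on the boundary. We include the standard argument.

\begin{proposition}\label{prop:ore}
Let $S$ be cancellative and left reversible with group of fractions $G$. Then $\partial\G(S)\cong G$ and $C_r^*(S)/I\cong C_r^*(G)$.
\end{proposition}
\begin{proof}
By \eqref{eq:thick}, every $h\in I_\ell(S)$ is the restriction of the left translation by some $\gamma(h)\in G$ to a nonempty right ideal. Thus $\emptyset\notin\J(S)$, the space $\partial\Omega(S)$ consists of the constant character $1$, and $\gamma$ identifies $\partial\G(S)$ with $G$.

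Since $\{sS\}$ is a foundation set for $S$, each $\lambda_s$ is unitary modulo $I$. We get a unitary representation $u$ of $G$ that generates $C_r^*(S)/I$. Given $a\in\mathbb C[G]$, choose $t\in S$ such that $at$ is supported in $S$. Then $\|u(a)\|=\|u(at)\|$ is at most the norm of $at$ on $\ell^2(S)\subseteq\ell^2(G)$. Hence $u$ extends to a surjection $C_r^*(G)\to C_r^*(S)/I$.

Direct $S$ by left divisibility. The vector states of the $\delta_s$ converge to a state $\omega$ on $C_r^*(S)$ such that $\omega(\lambda_h)=1$ if $\gamma(h)=e$, and $\omega(\lambda_h)=0$ otherwise. The ideal $I$ is densely spanned by operators $\lambda_{h'}\un_{X\setminus\bigcup_iX_i}\lambda_h$, and such an operator kills $\delta_s$ for all $s$ in the nonempty right ideal $h^{-1}X_1$. So $\omega$ vanishes on $I$. Its pullback to $C_r^*(G)$ is the canonical faithful trace, so the surjection is injective.
\end{proof}

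\subsection{Automatic Structures}
Let $T$ be a monoid generated by a finite alphabet $\Sigma$. For a word $w\in\Sigma^*$ we write $\bar w$ for its value in $T$, $|w|$ for its length and $w(i)$ for its prefix of length $i$. We put $w(i)=w$ if $i>|w|$. A language is regular if it is accepted by a finite automaton.

\begin{definition}[cf.~{\cite{ECH}, \cite{CRRT}}]\label{def:automatic}
The monoid $T$ is \textbf{automatic} if, for some $\Sigma$, there is a regular language $L\subseteq\Sigma^*$ such that
\begin{enumerate}[(I)]
\item every $g\in T$ is the value of exactly one word $w_g\in L$;
\item for each $a\in\Sigma$, the set of pairs $(w_g,w_{g\bar a})$, $g\in T$, is accepted by a finite automaton that reads the two words simultaneously, the shorter one being padded at its end.
\end{enumerate}
A monoid is \textbf{left automatic} if its opposite monoid is automatic.
\end{definition}

Uniqueness in (I) is not part of the usual definition, but it can always be arranged by keeping the shortlex least representatives, see \cite[Theorem~2.5.1]{ECH} and \cite{CRRT}. A group is isomorphic to its opposite, so it is automatic if and only if it is left automatic. We only use (II) through the usual finiteness of the set of word differences.

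\begin{lemma}\label{lem:differences}
Let $T$ be an automatic submonoid of a group $G$. There is a finite set $W=W^{-1}\subseteq G$ such that
$$
\overline{w_g(i)}^{\,-1}\,\overline{w_{g\bar a}(i)}\in W\qquad\text{for all }g\in T,\ a\in\Sigma,\ i\ge0.
$$
\end{lemma}
\begin{proof}
After reading $i$ letters of the pair $(w_g,w_{g\bar a})$, or all of it if it is shorter, the automaton in (II) can reach an accepting state in a bounded number of steps. So there are words $u,v$ of bounded length with $\overline{w_g(i)}\,\bar u\bar a=\overline{w_{g\bar a}(i)}\,\bar v$. The element in question is then $\bar u\bar a\bar v^{-1}$.
\end{proof}

\section{Boundary Quotients of Automatic Monoids}\label{sec:automatic}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:automatic}
Let $S$ be a cancellative, left reversible and left automatic monoid with group of fractions $G$. Then the following are equivalent:
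\begin{enumerate}[(i)]
\item $\G(S)$ is amenable;
\item $\partial\G(S)$ is amenable;
\item $C_r^*(S)$ is nuclear;
\item $C_r^*(S)/I$ is nuclear;
\item $C_r^*(S)/I$ is subhomogeneous;
\item $S$ has polynomial growth;
\item $G$ is virtually abelian.
\end{enumerate}
\end{theorem}

The case $S=G$ deserves a separate statement.

\begin{corollary}\label{cor:groups}
Every amenable automatic group is virtually abelian. In particular, every solvable automatic group is virtually abelian.
\end{corollary}

The substance of the theorem is the implication (ii)$\Rightarrow$(vii). We will work with the monoid $T=S^{-1}\subseteq G$, which is isomorphic to the opposite of $S$. Until Subsection~\ref{subsec:end}, $G$ can be any group and $T$ any automatic submonoid that generates $G$ as a group. We fix $\Sigma$, $L$ and $W$ as in Definition~\ref{def:automatic} and Lemma~\ref{lem:differences}.

\subsection{Tame and Wild States}
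Fix a deterministic automaton accepting $L$, and delete all states that do not lie on an accepting path. Let $Q$ be the set of remaining states. A \emph{loop} at $q\in Q$ is a nonempty word that labels a path from $q$ to $q$. Distinct loops at $q$ have distinct values in $G$, because they can be completed to words of $L$ by the same prefix and the same suffix.

Let $\FC(G)$ be the normal subgroup of elements with finite conjugacy class. We call a state $q$ \textbf{tame} if for every loop $x$ at $q$ some positive power of $\bar x$ lies in $\FC(G)$. Otherwise we call $q$ \textbf{wild}. States without loops are tame. The first step of the next proof is a variant of Mosher's argument for central loops \cite{Mo}.

\begin{lemma}\label{lem:tame}
There are normal subgroups $Z$ and $C$ of $G$ and a finite set $V\subseteq G$ such that
\begin{enumerate}[(i)]
\item $C$ has finite index in $G$ and centralizes $Z$;
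\item if a word $t$ labels a path whose states, except possibly the first, are all tame, then $\bar t\in VZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q$ be a tame state that has a loop, and let $u_q$ be a shortest one. We claim that every loop $x$ at $q$ is a power of $u_q$. Choose $k\geq1$ with $\bar u_q^{\,k}\in\FC(G)$. The centralizer of this element has finite index, so it contains $\bar x^{\,l}$ for some $l\ge1$. The loops $u_q^kx^l$ and $x^lu_q^k$ have the same value, so they are the same word. Since $|u_q|\le|x|$, we get $x=u_qx'$. As the automaton is deterministic, $x'$ is empty or a loop at $q$. The claim follows by induction on $|x|$. For a state $q$ without loops we let $u_q$ be the empty word.

Now choose one $k\geq1$ such that $\bar u_q^{\,k}\in\FC(G)$ for all tame $q$. Let $Z$ be generated by the conjugates of these elements, and let $C$ be the centralizer of $Z$. Both subgroups are normal. The group $Z$ has finitely many generators, each with a centralizer of finite index, which gives (i).

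Consider a nonempty path as in (ii). Its first letter $a_1$ leads to a tame state $q_1$. Follow the path until its last visit to $q_1$, and repeat this procedure with the remaining part. We obtain
$$
t=a_1u_{q_1}^{n_1}a_2u_{q_2}^{n_2}\cdots a_ru_{q_r}^{n_r},
$$
where $a_j\in\Sigma$, $n_j\ge0$, and the states $q_j$ are tame and distinct. Thus $r\le|Q|$. Each $\bar u_q$ has finite order modulo $Z$, so such words have only finitely many values in $G/Z$. This proves (ii).
\end{proof}

\subsection{Inserting Loops}
For every wild state $q$, choose a loop $x_q$ at $q$ such that no positive power of $\bar x_q$ lies in $\FC(G)$. After replacing these loops by powers, we may assume that they all have the same length $\ell$ and that $\bar x_q\in C$. The set
$$
K=\{v^{-1}\bar x_qv\mid v\in V,\ q\text{ wild}\}
$$
is finite and contained in $C$, and none of its elements has a positive power in $\FC(G)$.

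Let $T_0$ be the set of $g\in T$ for which the path of $w_g$ visits a wild state. For $g\in T_0$ write
$$
w_g=p_gt_g,
$$
where $p_g$ is the longest prefix that ends at a wild state. Denote by $x_g$ the chosen loop at that state, and put
$$
y_g=\bar p_g\,\bar x_g\,\bar p_g^{\,-1}.
$$
By Lemma~\ref{lem:tame} we have $\bar t_g=vz$ with $v\in V$ and $z\in Z$, and $z$ commutes with $v^{-1}\bar x_gv\in C$. Therefore
\begin{equation}\label{eq:bounded}
g^{-1}y_gg=\bar t_g^{\,-1}\,\bar x_g\,\bar t_g\in K\qquad(g\in T_0).
\end{equation}
Define $\iota(g)=\overline{p_gx_gt_g}=y_gg$. By a mean on $G$ we understand a finitely additive probability measure defined on all subsets.

\begin{lemma}\label{lem:insertion}
The map $\iota$ is an injection of $T_0$ into itself. If $g\in\iota^n(T_0)$, then $p_g$ ends with $x_g^n$. For every right invariant mean $m$ on $G$ and every $E\subseteq T_0$ we have $m(\iota(E))=m(E)$.
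\end{lemma}
\begin{proof}
The word $p_gx_gt_g$ is accepted, so it equals $w_{\iota(g)}$. It follows that $\iota(g)\in T_0$ and
$$
p_{\iota(g)}=p_gx_g,\qquad x_{\iota(g)}=x_g,\qquad t_{\iota(g)}=t_g.
$$
This gives the first two statements. By \eqref{eq:bounded}, the set $T_0$ splits into finitely many pieces on each of which $\iota$ is right multiplication by an element of $K$. The images of these pieces are disjoint because $\iota$ is injective, and the last statement follows.
\end{proof}

We next show that, once the periodic part is long enough, a fixed power of $y_g$ does not change when $g$ is replaced by a neighbour. Put
$$
n_0=(|Q|+1)|W|,\qquad n=n_0+|W|,\qquad M=|W|!\,.
$$

\begin{lemma}\label{lem:neighbours}
Suppose $g,g'\in\iota^n(T_0)$ and $g'=g\bar a^{\pm1}$ for some $a\in\Sigma$. Then $y_g^M=y_{g'}^M$.
\end{lemma}
\begin{proof}
By symmetry we may assume that $|p_g|\ge|p_{g'}|$. Consider the word differences
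$$
d(i)=\overline{w_g(i)}^{\,-1}\,\overline{w_{g'}(i)}\in W
$$
at the times $i_j=|p_g|-j\ell$, $0\le j\le n$. Between two consecutive such times the word $w_g$ reads $x_g$.

We first show that $i_{n_0}\le|p_{g'}|$. Suppose not. For $0\le j\le n_0$, record $d(i_j)$ together with the state reached by $w_{g'}(i_j)$, using an extra symbol in place of the state if $i_j>|w_{g'}|$. All recorded states are tame. There are $n_0+1$ times and at most $n_0$ possible records, so two times $i<i'$ have the same record. Then $w_g(i')=w_g(i)x_g^k$ with $k\geq1$, and $w_{g'}(i')=w_{g'}(i)u$, where $u$ is empty or a loop at a tame state. The equality $d(i')=d(i)$ becomes
$$
\bar x_g^{\,k}=d(i)\,\bar u\,d(i)^{-1}.
$$
So a positive power of $\bar x_g$ lies in $\FC(G)$, which contradicts the choice of $x_g$.

It follows that
$$
|p_{g'}|-n\ell\le i_j\le|p_{g'}|\qquad(n_0\le j\le n).
$$
Thus these $|W|+1$ times lie both in the final stretch $x_g^n$ of $p_g$ and in the final stretch $x_{g'}^n$ of $p_{g'}$. Within the first stretch, advancing by $\ell$ letters multiplies the value of a prefix on the left by $y_g$. Indeed, write $p_g=p\,x_g^n$, so that $y_g=\bar p\,\bar x_g\,\bar p^{\,-1}$. If $r$ is a prefix of $x_g$, then advancing by $\ell$ letters changes $p\,x_g^jr$ into $p\,x_g^{j+1}r$. The same holds for the second stretch and $y_{g'}$.

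At two of the $|W|+1$ times, say $i$ and $i+k\ell$ with $1\le k\le|W|$, the word differences agree. Since
$$
d(i+k\ell)=\overline{w_g(i)}^{\,-1}\,y_g^{-k}\,y_{g'}^{k}\,\overline{w_{g'}(i)},
$$
we get $y_g^k=y_{g'}^k$. As $k$ divides $M$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:key}
If there is a right invariant mean $m$ on $G$ with $m(T)=1$, then $G$ is virtually abelian.
\end{proposition}
\begin{proof}
If $Z$ has finite index, then $Z\cap C$ is an abelian subgroup of finite index. Assume for contradiction that $Z$ has infinite index. Then every coset of $Z$ has infinitely many disjoint right translates, so $m(VZ)=0$. Lemma~\ref{lem:tame} gives $T\setminus T_0\subseteq VZ$, hence $m(T_0)=1$. By Lemma~\ref{lem:insertion}, the set $E=\iota^n(T_0)$ also has mean $1$.

Let $B_r$ be the ball of radius $r$ in $G$ with respect to the generators $\bar a^{\pm1}$, $a\in\Sigma$. The set $\bigcap_{h\in B_r}Eh^{-1}$ has mean $1$, so there is $g\in G$ with $gB_r\subseteq E$. Applying Lemma~\ref{lem:neighbours} along paths in $gB_r$, we get $y_{gh}^M=y_g^M$ for all $h\in B_r$. Put $K_M=\{f^M\mid f\in K\}$ and $f_r=g^{-1}y_g^Mg\in K_M$. By \eqref{eq:bounded},
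$$
h^{-1}f_rh=(gh)^{-1}y_{gh}^M(gh)\in K_M\qquad\text{for all }h\in B_r.
$$
Since $K_M$ is finite, some $f\in K_M$ equals $f_r$ for infinitely many $r$. All conjugates of $f$ then lie in $K_M$, so $f\in\FC(G)$. But $K_M$ is disjoint from $\FC(G)$, a contradiction.
\end{proof}

\subsection{Amenability of the Groupoids}\label{subsec:end}

\begin{proof}[Proof of Theorem~\ref{thm:automatic}]
We identify $\partial\G(S)$ with $G$ and $C_r^*(S)/I$ with $C_r^*(G)$ by Proposition~\ref{prop:ore}.

Assume (ii). The monoid $T=S^{-1}$ is automatic and generates $G$. By \eqref{eq:thick}, every finite subset of $G$ has a left translate inside $T$. Left translation does not affect the right F\o lner condition, so $G$ has a right F\o lner sequence consisting of subsets of $T$. A weak$^*$ limit point of the normalized counting measures is a right invariant mean with $m(T)=1$. Proposition~\ref{prop:key} now gives (vii).

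The other implications are standard. Conditions (i) and (iii) are equivalent by Lemma~\ref{lem:model}, and the same lemma applied to $G$ shows that (ii) and (iv) are equivalent. A submonoid of an amenable group has a nuclear C$^*$-algebra \cite[Theorem~5.6.44 and Corollary~5.6.45]{CELY}, and nuclearity passes to quotients. So (vii)$\Rightarrow$(iii)$\Rightarrow$(iv). The irreducible representations of a virtually abelian group have bounded dimension, so (vii)$\Rightarrow$(v)$\Rightarrow$(iv). Since $G$ is finitely generated, (vii) implies (vi).

Finally, assume (vi), and let $S_r$ be the set of products of at most $r$ generators of $S$. Then $\liminf_r|S_{r+1}|/|S_r|=1$, and $S_r\cup aS_r\subseteq S_{r+1}$ for every generator $a$. So a subsequence of $(S_r)_r$ is a F\o lner sequence for $G$, which gives (ii).
\end{proof}

\begin{remark}
Free monoids show that reversibility cannot be omitted. The side of the automatic structure also matters. The monoid $S=\langle a,b\mid ba=ab^2\rangle$ is cancellative and left reversible, and its group of fractions is the solvable group $BS(1,2)$. With $c=ab$, every element has a unique representative in $b^*\{a,c\}^*$. Right multiplication by $a$ or $c$ appends a letter, and right multiplication by $b$ increments a binary counter with digits $a$ and $c$. Hence $S$ is automatic, while by the theorem it is not left automatic.
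\end{remark}

\section{Isotropy Groups of Monoids with a Finite Garside Family}\label{sec:garside}

In this section $S$ is a cancellative right LCM monoid without nontrivial invertible elements. We write $s\le t$ if $t\in sS$. This is a partial order, and two elements $s,t$ with a common upper bound have a least upper bound $s\vee t$.

\begin{definition}[cf.~{\cite{DDG}, \cite{DDH}}]
A \textbf{finite Garside family} in $S$ is a finite generating set $\F\ni e$ such that
\begin{enumerate}[(I)]
\item if $s,t\in S$ and $st\in\F$, then $t\in\F$;
\item if $s,t\in\F$ have a common upper bound, then $s\vee t\in\F$.
\end{enumerate}
\end{definition}

In a Garside monoid, where as usual the Garside element is required to have finitely many divisors, these divisors form such a family \cite{DDG}. Every finitely generated Artin monoid has one as well \cite{DDH}. We will prove the following.

\begin{theorem}\label{thm:garside}
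Assume $S$ has a finite Garside family, and let $\chi\in\Omega(S)$. Then every amenable subgroup of the isotropy group $\G(S)^\chi_\chi$ embeds in $\Z^k\rtimes\Sym(k)$ for some $k\geq0$. In particular, it is finitely generated and virtually abelian.
\end{theorem}

A Garside monoid is left reversible, so by Proposition~\ref{prop:ore} its group of fractions is the isotropy group at the boundary point. We therefore get:

\begin{corollary}\label{cor:garside-groups}
Every amenable subgroup of a Garside group is finitely generated and virtually abelian.
\end{corollary}

\subsection{The Lattice of a Character}
We first let the isotropy groups act on lattices of the following kind.

\begin{definition}\label{def:lattice}
Let $N\geq1$. An \textbf{$N$-lattice} is a nonempty lattice $Y$ with an order automorphism $\Delta$ such that
\begin{enumerate}[(I)]
\item for every $y\in Y$ we have $y\le\Delta y$, and the interval $[y,\Delta y]$ has at most $N$ elements;
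\item for all $y,z\in Y$ there is $n\ge0$ with $z\le\Delta^ny$.
\end{enumerate}
Groups will always act on $Y$ by order automorphisms that commute with $\Delta$.
\end{definition}

If $y\le z\le\Delta^ny$, then the elements $z_i=z\wedge\Delta^iy$ satisfy
\begin{equation}\label{eq:chain}
z_0=y,\qquad z_n=z,\qquad z_i\le z_{i+1}\le\Delta z_i.
\end{equation}
Hence $[y,\Delta^ny]$ has at most $N^n$ elements. In particular, all intervals are finite and $Y$ is countable.

We will form direct limits along maps that preserve the order but not the lattice operations. In such a limit, an equality or inequality holds if it holds at some finite stage. The next lemma shows that our limits are again lattices.

\begin{lemma}\label{lem:interpolation}
Let $Y$ be a partially ordered set with finite intervals in which any two elements have an upper and a lower bound. Assume that whenever $y,y'\le z,z'$, there is $w$ with $y,y'\le w\le z,z'$. Then $Y$ is a lattice.
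\end{lemma}
\begin{proof}
Since intervals are finite, any two elements $y,y'$ have a minimal upper bound $z$. If $z'$ is another upper bound and $y,y'\le w\le z,z'$, then $w=z$, so $z\le z'$. Meets are obtained in the same way.
\end{proof}

\begin{proposition}\label{prop:lattice}
Assume $S$ has a finite Garside family $\F$, and let $\chi\in\Omega(S)$. Then $\G(S)^\chi_\chi$ acts freely on an $|\F|$-lattice.
\end{proposition}
\begin{proof}
The set $D=\{s\in S\mid\chi(sS)=1\}$ contains $e$ and is closed under left divisors. Any two of its elements have a least upper bound, which again lies in $D$. Define $\Phi\colon D\to D$ by
$$
\Phi(s)=\bigvee\{sf\mid f\in\F,\ sf\in D\}.
$$
Then $\Phi(s)\in s\F$, since $\F$ is closed under least upper bounds.

The map $\Phi$ preserves the order. As $\F$ generates $S$, it suffices to compare $s$ with $sf\in D$, where $f\in\F$. We have $\Phi(s)=sff'$ with $ff'\in\F$. Then $f'\in\F$, so $\Phi(s)\le\Phi(sf)$. By induction we also see that $s\le\Phi^n(e)$ whenever $s\in D$ is a product of $n$ elements of $\F$. Thus
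\begin{equation}\label{eq:cofinal}
\text{for every }s\in D\text{ we have }\Phi^n(D)\subseteq sS\text{ for all large }n.
\end{equation}

Next we bound the intervals in $D$. If $s\le y\le\Phi(s)$, then $\Phi(s)=yf$ with $f\in\F$, and $f$ determines $y$ by right cancellation. So $[s,\Phi(s)]$ has at most $|\F|$ elements. For the same reason, the elements of $\F$ have at most $|\F|^2$ left divisors in total. If $s\le y\le\Phi^n(s)$, then the elements $y_i=y\vee\Phi^i(s)$ satisfy $y_0=y$, $y_n=\Phi^n(s)$ and $y_i\le y_{i+1}\le\Phi(y_i)$. So $\Phi^n(s)=yd_1\cdots d_n$, where each $d_i$ is a left divisor of an element of $\F$. Hence $[s,\Phi^n(s)]$ has at most $|\F|^{2n}$ elements.

Let $Y$ be the direct limit of the ordered sets $D\xrightarrow{\Phi}D\xrightarrow{\Phi}\cdots$. The map $\Phi$ induces an order automorphism $\Delta$ of $Y$ with $y\le\Delta y$. Condition (II) of Definition~\ref{def:lattice} follows from \eqref{eq:cofinal}. Finitely many elements of an interval $[y,\Delta^ny]$ come from an interval $[s,\Phi^n(s)]$ at a finite stage, so the above bounds hold in $Y$. The interpolation property in Lemma~\ref{lem:interpolation} holds in $D$, where joins exist, and passes to the limit. Hence $Y$ is an $|\F|$-lattice.

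Let $[st^{-1},\chi]$ be an element of the isotropy group. Then $t\in D$, and for $u\in S$ we have $tu\in D$ if and only if $su\in D$. So $st^{-1}$ restricts to an order isomorphism $D\cap tS\to D\cap sS$ that commutes with $\Phi$. By \eqref{eq:cofinal} it induces an automorphism of $Y$, which depends only on the germ at $\chi$. This defines an action of the isotropy group. If the automorphism has a fixed point, then $st^{-1}$ fixes some $v\in D$. It is then the identity on $vS$, so its germ is trivial. The action is therefore free.
\end{proof}

\subsection{Rigid Lattices}
Fix $N$ and a group $H$. By an \emph{$H$-lattice} we mean an $N$-lattice with a free action of $H$. A \emph{morphism} of $H$-lattices is an order preserving map that commutes with $H$ and $\Delta$. It need not preserve joins or meets. We call an $H$-lattice \textbf{rigid} if all its endomorphisms are order automorphisms.

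\begin{lemma}\label{lem:rigid}
If there is an $H$-lattice, then there is a rigid one.
\end{lemma}
\begin{proof}
The direct limit of a sequence of morphisms is again an $H$-lattice. Indeed, the bounds on intervals, condition (II), interpolation and freeness all pass to the limit, and Lemma~\ref{lem:interpolation} applies.

For a nonempty finite subset $B$ of an ordered set, let $c(B)$ be the number of pairs $(y,z)\in B\times B$ with $y\not\le z$. This number increases strictly when $B$ is enlarged. If $f$ preserves the order, then $c(f(B))\le c(B)$, with equality if and only if $f$ is an order embedding on $B$.

For an $H$-lattice $Y$ with a base point $x$, and for $j\geq1$, put $B_j(x)=[\Delta^{-j}x,\Delta^jx]$ and
$$
r_j(Y,x)=\min_f c\big(f(B_j(x))\big)\le N^{4j},
$$
where $f$ runs over all morphisms with domain $Y$. A morphism $f\colon Y\to Y'$ maps $B_j(x)$ into $B_j(f(x))$, so
\begin{equation}\label{eq:monotone}
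r_j(Y,x)\le r_j(Y',f(x)).
\end{equation}

Starting from any $(Y_0,x_0)$, we construct base point preserving morphisms $f_n\colon Y_{n-1}\to Y_n$ as follows. First map $Y_{n-1}$ to a pointed $H$-lattice for which $r_n$ is as large as possible, and call this value $\rho_n$. By \eqref{eq:monotone}, we have $r_n=\rho_n$ on the target of every further morphism. Then apply $n$ more morphisms in succession, choosing the $j$-th one to attain the minimum that defines $r_j$. Let $f_n$ be the composite of these $n+1$ morphisms. Then
$$
c\big(f_n(B_j(x_{n-1}))\big)\le\rho_j\qquad(j\le n).
$$

Let $(Y,x)$ be the direct limit. The finite set $B_j(x)$ lies in the image of $B_j(x_{n-1})$ for large $n$, so $c(B_j(x))\le\rho_j$. For every morphism $f$ with domain $Y$ we get
$$
\rho_j=r_j(Y,x)\le c\big(f(B_j(x))\big)\le c(B_j(x))\le\rho_j.
$$
The sets $B_j(x)$ exhaust $Y$, so every such $f$ is an order embedding. In particular, $r_j(Y,x')=c(B_j(x'))$ for all $x'\in Y$. If $f$ is an endomorphism of $Y$, it follows that
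$$
c\big(B_j(f(x))\big)=r_j(Y,f(x))=\rho_j=c\big(f(B_j(x))\big).
$$
Hence $f(B_j(x))=B_j(f(x))$ for all $j$, and $f$ is surjective.
\end{proof}

For the rest of this subsection, $Y$ is a rigid $H$-lattice and $x\in Y$ is a base point. Let $A$ be the group of endomorphisms of $Y$, ordered pointwise. Note that $\Delta\in A$.

\begin{lemma}\label{lem:translations}
The map $a\mapsto ax$ is an order embedding of $A$ into $Y$. As an ordered group, $A$ is isomorphic to $\Z^r$ with the coordinatewise order, for some $r\ge0$.
\end{lemma}
\begin{proof}
The pointwise join and meet of two endomorphisms are endomorphisms. So $A$ is a lattice ordered group, and $a\mapsto ax$ preserves joins and meets. Suppose $ax=x$. Then $a\vee\id$ fixes $x$, so it permutes each of the finite sets $[\Delta^{-j}x,\Delta^jx]$. It can only move points upwards, so it is the identity. Similarly $a\wedge\id=\id$, hence $a=\id$. Thus $a\mapsto ax$ is an injective lattice homomorphism, and therefore an order embedding.

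In particular, intervals in $A$ are finite. By a theorem of Birkhoff \cite{Bi}, a lattice ordered group whose positive cone satisfies the descending chain condition is a direct sum of copies of $\Z$ with the coordinatewise order. There are only finitely many summands, since every element of $A$ is dominated by a power of $\Delta$.
\end{proof}

We write $a_1,\dots,a_r$ for the coordinates of $a\in A$. A function $\Psi\colon Y\to\R$ is \emph{submodular} if
\begin{equation}\label{eq:submodular}
\Psi(y\vee z)+\Psi(y\wedge z)\le\Psi(y)+\Psi(z)\qquad(y,z\in Y),
\end{equation}
and \emph{modular} if equality always holds. The next proof is Topkis's argument \cite{To} combined with rigidity.

\begin{lemma}\label{lem:descent}
Let $\Psi$ be submodular, and assume that the functions $\Psi\circ\Delta-\Psi$ and $\Psi\circ h-\Psi$, $h\in H$, are constant. Then there is $a\in A$ such that, for every $y\in Y$, the element $ay$ is the largest minimizer of $\Psi$ on $[y,\Delta y]$.
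\end{lemma}
\begin{proof}
Let $M(y)$ be the set of minimizers of $\Psi$ on the finite set $[y,\Delta y]$. Suppose $y\le y'$, $z\in M(y)$ and $z'\in M(y')$. Then $z\wedge z'\in[y,\Delta y]$ and $z\vee z'\in[y',\Delta y']$. So $\Psi(z\wedge z')\ge\Psi(z)$, and \eqref{eq:submodular} gives $z\vee z'\in M(y')$. For $y=y'$ this shows that $M(y)$ has a largest element $ay$. For general $y\le y'$ it shows that $ay\le ay'$. By the assumption on $\Psi$, the map $a$ commutes with $H$ and $\Delta$. Hence $a\in A$.
\end{proof}

\subsection{Amenable Groups Acting on Lattices}
In view of Proposition~\ref{prop:lattice}, the following result completes the proof of Theorem~\ref{thm:garside}.

\begin{theorem}\label{thm:lattice}
An amenable group that acts freely on an $N$-lattice embeds in $\Z^k\rtimes\Sym(k)$ for some $k\ge0$.
\end{theorem}
\begin{proof}
Let $H$ be the group. By Lemma~\ref{lem:rigid} there is a rigid $H$-lattice $Y$. Let $x$ and $A\cong\Z^r$ be as above, and let $m_1,\dots,m_r$ be the coordinates of $\Delta$. We proceed in four steps.

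\smallskip
\underline{Step 1:} Averaging horofunctions.

For $1\le i\le r$, let $P_i$ be the set of functions $b\colon Y\to\Z$ such that
$$
b(x)=0,\qquad b(y\vee z)=\max\{b(y),b(z)\},\qquad b(ay)=b(y)+a_i
$$
for all $y,z\in Y$ and $a\in A$. Define $P_i'$ in the same way, with the middle condition replaced by $b(y\wedge z)=\min\{b(y),b(z)\}$. These sets are nonempty, as they contain, respectively,
$$
y\mapsto\min\{a_i\mid a\in A,\ y\le ax\}\qquad\text{and}\qquad y\mapsto\max\{a_i\mid a\in A,\ ax\le y\}.
$$
The extrema exist by Lemma~\ref{lem:translations}, because every $y$ lies in some interval $[\Delta^{-j}x,\Delta^jx]$. All functions in $P_i\cup P_i'$ preserve the order, so on this interval they are bounded in absolute value by $jm_i$. Hence $P_i$ and $P_i'$ are compact in the topology of pointwise convergence.

The group $H$ acts on both spaces by $(hb)(y)=b(h^{-1}y)-b(h^{-1}x)$. By amenability there are invariant probability measures $\nu_i$ on $P_i$ and $\nu_i'$ on $P_i'$. Put
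$$
F_i(y)=\int b(y)\,d\nu_i(b),\qquad F_i'(y)=\int b(y)\,d\nu_i'(b).
$$
Both functions preserve the order and increase by $a_i$ under $a\in A$. By invariance of the measures, they change by constants under elements of $H$. Every $b\in P_i$ is submodular, since $b(y\wedge z)\le\min\{b(y),b(z)\}$. Similarly, $-b$ is submodular for $b\in P_i'$. So $F_i$ and $-F_i'$ are submodular.

\smallskip
\underline{Step 2:} Every $b\in\supp\nu_i$ is modular.

The function $\Psi=F_i-F_i'$ satisfies the assumptions of Lemma~\ref{lem:descent} and is $A$-invariant. With $a$ as in that lemma, we get $\Psi(y)=\Psi(ay)\le\Psi(z)$ whenever $y\le z\le\Delta y$. By \eqref{eq:chain}, the function $\Psi$ preserves the order. For arbitrary $y,z\in Y$ choose $n$ with $z\le\Delta^ny$. Then $\Psi(z)\le\Psi(\Delta^ny)=\Psi(y)$, so $\Psi$ is constant. It follows that $-F_i$ is submodular too, so $F_i$ is modular. For fixed $y,z$, the function
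$$
b\mapsto b(y)+b(z)-b(y\vee z)-b(y\wedge z)
$$
on $P_i$ is continuous and nonnegative and has integral zero. Hence it vanishes on $\supp\nu_i$.

\smallskip
\underline{Step 3:} The set $\B=\bigcup_i\supp\nu_i$ is finite.

Let $b\in\supp\nu_i$ and $y\in[x,\Delta^nx]$ with $n\geq1$. Modularity gives
$$
b(y)=b(y\wedge\Delta x)+b(y\vee\Delta x)-m_i=b(y\wedge\Delta x)+b(\Delta^{-1}y\vee x).
$$
Here $y\wedge\Delta x\in[x,\Delta x]$ and $\Delta^{-1}y\vee x\in[x,\Delta^{n-1}x]$. By induction on $n$, and since $b\circ\Delta=b+m_i$, the function $b$ is determined by its restriction to the finite set $[x,\Delta x]$. On this set it takes values in $\{0,\dots,m_i\}$.

\smallskip
\underline{Step 4:} The set $\B$ separates the points of $Y$.

Apply Lemma~\ref{lem:descent} to $F=\sum_iF_i$. The resulting element $a$ satisfies $ay\ge y$, so $a_i\ge0$ for all $i$. Since $F$ preserves the order, $y$ is itself a minimizer on $[y,\Delta y]$. Hence $\sum_ia_i=F(ay)-F(y)=0$, and $a=\id$. So $y$ is the only minimizer, and by \eqref{eq:chain} the function $F$ is strictly increasing. Now suppose that $b(y)=b(z)$ for all $b\in\B$. Then $F(y\vee z)=F(y)=F(z)$, which forces $y=y\vee z=z$.

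\smallskip
To finish, consider the set of functions $b+n$ with $b\in\B$ and $n\in\Z$. The group $\Z$ acts freely on it by adding constants, with $k=|\B|$ orbits. The group $H$ acts on it by $f\mapsto f\circ h^{-1}$, and the two actions commute. This gives a homomorphism $H\to\Z^k\rtimes\Sym(k)$. By Step 4 its kernel acts trivially on $Y$, so by freeness the kernel is trivial.
\end{proof}

\section{Consequences for the Ideal Structure}\label{sec:ideals}

We keep the assumptions of Section~\ref{sec:garside}. The first consequence is a restriction on nuclear semigroup C$^*$-algebras that holds without reversibility.

\begin{corollary}
Assume that $S$ has a finite Garside family and that $C_r^*(S)$ is nuclear. Then all isotropy groups of $\G(S)$ are finitely generated and virtually abelian. Every primitive ideal of $C_r^*(S)$ is induced from a finite dimensional irreducible representation of an isotropy group.
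\end{corollary}
\begin{proof}
By Lemma~\ref{lem:model}, the groupoid $\G(S)$ is amenable and $C_r^*(S)\cong C^*(\G(S))$. Its isotropy groups are then amenable, and Theorem~\ref{thm:garside} applies. For a second countable amenable Hausdorff \'etale groupoid, every primitive ideal is induced from an irreducible representation of an isotropy group \cite{IW}. Irreducible representations of virtually abelian groups are finite dimensional.
\end{proof}

Theorem~\ref{thm:garside} also gives information when the boundary quotient is not nuclear. Recall that the amenable radical of a group is its largest amenable normal subgroup.

\begin{corollary}
Let $S$ be a Garside monoid with group of fractions $G$, and let $R$ be the amenable radical of $G$. Then $R$ is finitely generated and virtually abelian, and $C_r^*(G/R)$ is simple. The map $J\mapsto J\cap C^*(R)$ is a bijection from the maximal ideals of $C_r^*(S)/I\cong C_r^*(G)$ onto the maximal $G$-invariant ideals of the subhomogeneous algebra $C^*(R)$.
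\end{corollary}
\begin{proof}
By Corollary~\ref{cor:garside-groups}, all amenable subgroups of $G$, including $R$, are finitely generated and virtually abelian. So $G$ has only countably many amenable subgroups. The same holds for $G/R$, since amenable subgroups of $G/R$ have amenable preimages. Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO} proved that a group with trivial amenable radical and only countably many amenable subgroups has a simple reduced C$^*$-algebra. This applies to $G/R$.

The algebra $C_r^*(G)$ is a reduced twisted crossed product of $C^*(R)$ by $G/R$. Bryder and Kennedy \cite{BK} proved that, for a reduced twisted crossed product of a unital C$^*$-algebra by a C$^*$-simple group, intersection with the coefficient algebra is a bijection from the maximal ideals onto the maximal invariant ideals. Together with Proposition~\ref{prop:ore} this gives the last statement.
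\end{proof}

\end{document}
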